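\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{rmks}{\begin{trivlist}\item[]{\bf Remarks:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\title{Higher Teichm\"uller spaces and their classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
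\maketitle

\section{Introduction}

The question behind this paper is what becomes of the higher Teichm\"uller spaces of \cite{Hit1} when the rank tends to infinity. On a compact Riemann surface $\Sigma$ of genus at least two, a point of the space for $SL(n,\R)$ is specified by a spectral curve of degree $n$ in $T^*\Sigma$, and its flat connection is found by solving the Higgs bundle equations. In \cite{Hit2} Hitchin considered the same equations with $SU(n)$ replaced by the area-preserving diffeomorphisms of the sphere. A solution is then a hyperk\"ahler metric on a disc bundle $D\subset T^*\Sigma$ which is folded along the boundary. He proposed that these metrics form the Teichm\"uller space of $SL(\infty,\R)$, that the spaces of finite rank are its quantizations, and that the fold is the counterpart of the holonomy.

Biquard \cite{Biq} showed that near the canonical model the folded metrics are parametrized by holomorphic differentials of all degrees, and framed their construction as a Monge--Amp\`ere problem with free boundary. The Finsler metrics defined by their folds are studied in \cite{Hit3}, where the idea of a classical limit is raised again, and a different space for $n=\infty$, based on cross ratios, is due to Labourie \cite{Lab}. The link between folded metrics and solutions of finite rank has however remained an analogy, resting on the approximation of Poisson brackets by commutators \cite{BMS}. We know of no convergence statement beyond the solutions induced from $SL(2,\R)$. We shall prove a general one, both for the Higgs fields and for the flat connections.

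Write the Higgs field as $\Phi=nA\,dz$, let $w\,dz$ be the canonical 1-form, and consider on $T^*\Sigma$
$$h_n=\frac1n\log|\det(w-A)|^2,\qquad u_n=\frac1{n-1}\log|\adj(w-A)|^2,$$
where $\adj$ is the adjugate matrix. The first function knows only the spectral curve, while the second involves the solution of the equations. Our main result, Theorem \ref{limit}, says that if the spectral curves of $A$ stay in a compact set and $h_n\to h$, then $u_n$ converges to the unique plurisubharmonic solution of
$$u\ge h,\qquad \det(u_{j\bar k})\le 4,\qquad \det(u_{j\bar k})=4\ \text{ where } u>h.$$
The last equation is the hyperk\"ahler condition for $\omega_1=\frac i4\partial\bar\partial u$. The normalized trace of any polynomial in $A$ and $A^*$ converges at the same time to the corresponding integral against $\omega_1$ along the fibres. There is no smallness or symmetry assumption.

Theorem \ref{all} determines the set of limits. It consists of all suitably normalized potentials with $\det(u_{j\bar k})\le4$, and it contains every folded hyperk\"ahler metric on a disc bundle in $T^*\Sigma$. Each such metric therefore does have quantizations in the higher Teichm\"uller spaces.

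The last result concerns holonomy. When the discs are strictly convex the fold is the unit cotangent bundle of a Finsler metric, with distance $d_D$ on the universal covering. If $T_n(z,z')$ is parallel transport for the flat $SL(n,\R)$-connections of a quantization, measured in the harmonic metric, then Theorem \ref{holonomy} gives
$$\frac1n\log\|T_n(z,z')\|\longrightarrow d_D(z,z').$$
The geometry of the fold is thus the limit of the geometry of the equivariant harmonic maps. One consequence is that these Finsler metrics have no conjugate points.

The Monge--Amp\`ere equation arises from two inequalities of different origin. One is an uncertainty principle for the adjugate, and starts from Simpson's Bochner formula \cite{Sim2}. The other compares the harmonic metric on one half of the bundle with a Bergman metric, using the curvature formula of Berndtsson \cite{Ber} and an estimate of Li \cite{Li}. The closest precedent for this comparison is the work of Wu \cite{Wu} and Finski \cite{Fin} relating Hermitian--Yang--Mills metrics on direct images to the Wess--Zumino--Witten equation, where there is no Higgs field and no obstacle. Two other analogies have guided us: the obstacle problem for random normal matrices \cite{HM}, and the fact that the pseudospectrum of a Toeplitz operator sees the range of its symbol \cite{BU}. The real version of our obstacle problem was studied by Savin \cite{Sav}.

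\section{Potentials and folds}
\subsection{The obstacle problem}

Let $\lambda\,dzd\bar z$ be the metric of curvature $-4$ on $\Sigma$, so that $(\log\lambda)_{z\bar z}=2\lambda$. Lebesgue measure $dV$ in the coordinates $(z,w)$ is globally defined on $X=T^*\Sigma$, which we compactify to $\bar X=\PP(1\oplus K)=X\cup\Sigma_\infty$. Formulae with derivatives in $z$ refer to a fixed local coordinate. Elsewhere we normalize the coordinate so that $\lambda=1$ at the point concerned, and $\int_\Sigma$ is taken with respect to the area form. Constants $C$ never depend on $n$.

A {\it weight} is a collection of local functions $u$ on $X$ such that $u-\log\lambda$ is globally defined. An example is $\varphi_0=\log(|w|^2+\lambda)$, and we call $u$ bounded, continuous or smooth if $u-\varphi_0$ has that property on $\bar X$. The form $i\partial\bar\partial\varphi_0$ is semipositive on $\bar X$ with positive volume, and $i\partial\bar\partial(\varphi_0+\epsilon\log\lambda)$ is K\"ahler for $\epsilon>0$.

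Let $\cP$ be the set of plurisubharmonic weights which are pluriharmonic outside a compact set and satisfy $u=\log|w|^2+O(|w|^{-2})$, and let $\cP_b$ consist of the bounded ones. On the fibre over $z$ such a weight is the logarithmic potential of a probability measure $\mu_{u,z}=\pi^{-1}u_{w\bar w}\,d^2w$, and integrating over $\Sigma$ gives a measure $\mu_u$ on $X$. If $v-u$ has compact support then
\begin{equation}\label{moment}
\int|w|^2(d\mu_v-d\mu_u)=\frac1\pi\int(v-u)\,dV.
\end{equation}

For a bounded plurisubharmonic weight, $\MA(u)$ denotes the Bedford--Taylor measure extending $\det(u_{j\bar k})\,dV$. Its total mass is independent of $u$. The standard facts of pluripotential theory which we use can be found in \cite{GZ}. Where $u$ is smooth and $u_{w\bar w}>0$ we put
$$c(u)=u_{z\bar z}-|u_{z\bar w}|^2/u_{w\bar w},\qquad\text{so that}\qquad \MA(u)=\pi c(u)\,\mu_u.$$
Given $h\in\cP$, the {\it obstacle problem} asks for $u\in\cP_b$ with
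\begin{equation}\label{obst}
u\ge h,\qquad \MA(u)\le4\,dV,\qquad \MA(u)=4\,dV\ \text{ on }\{u>h\}.
\end{equation}

\begin{prp}\label{unique}
There is at most one solution of (\ref{obst}).
\end{prp}
\begin{prf}
Let $u,u'$ be solutions and $v=\max(u,u')$. On $\{u>u'\}$ we have $u>h$, so there $\MA(v)=4\,dV\ge\MA(u')$. On the complement $\MA(v)\ge\MA(u')$ by Demailly's inequality. The total masses agree, so $\MA(v)=\MA(u')$. In a big cohomology class a bounded potential is determined up to a constant by its Monge--Amp\`ere measure \cite[Theorem A]{BEGZ}, and here the constant vanishes at infinity. So $u\le u'$, and we can exchange the two.
\end{prf}

\subsection{Folded metrics}

Let $D=\{r\ge0\}\subset X$ be a compact domain whose fibres $D_z$ are discs and whose smooth boundary $N$ is transverse to the fibres. Its double $M=\{(y,x)\in X\times\R: x^2=r(y)\}$ is a sphere bundle over $\Sigma$ with the involution $x\mapsto-x$. Following \cite{Hit2}, a {\it folded hyperk\"ahler metric} on $D$ is given by a smooth closed 2-form $\omega_1$ on $M$ which is odd under the involution, symplectic on the fibres, and on $\{x>0\}$ is a K\"ahler form making a hyperk\"ahler triple with $\omega_2+i\omega_3=dw\wedge dz$. By a dilation and a translation by a holomorphic 1-form we arrange that $D_z$ has area $\pi/2$ and centre of mass $0$. The canonical model then has $D=\{|w|\le1/2\}$.

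\begin{prp}\label{fold}
A folded hyperk\"ahler metric has a continuous potential $u\in\cP_b$, for which $\frac i4\partial\bar\partial u$ is $\omega_1$ extended by zero and $\MA(u)=4\cdot1_D\,dV$. It solves (\ref{obst}) for any $h\in\cP$ with $h\le u$ and $h=u$ outside $D$. The boundary of $D$ is strictly pseudoconcave.
\end{prp}
\begin{prf}
Being odd, $\omega_1$ restricts to zero on $N$, so nearby $\omega_1=d(x\alpha)$ for a smooth 1-form $\alpha$. Its extension by zero is therefore a closed positive current on $\bar X$. Cutting off $x\alpha$ gives a smooth representative of its class, and Stokes's theorem shows that the self-intersection is $\int_D\omega_1^2$. The class has the same degrees as $\frac i4\partial\bar\partial\varphi_0$ on a fibre and on $\Sigma_\infty$, so the current is $\frac i4\partial\bar\partial u$ for a plurisubharmonic weight $u$. Now $u-\log|w|^2$ is pluriharmonic near $\Sigma_\infty$, hence constant on it, and we make the constant zero. Then $u$ is the fibrewise potential of $2\omega_1/\pi$, whose density is $O(r^{-1/2})$, and so $u$ is continuous and in $\cP_b$. In the interior of $D$ the equation $\omega_1^2=\omega_2^2$ reads $\det(u_{j\bar k})=4$. This accounts for the total mass of $\MA(u)$, so there is none on $N$, and the second assertion follows.

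The form $\omega_1^2=2x\,dx\wedge\alpha\wedge d\alpha+O(x^2)$ vanishes transversally on $N$, as the pull-back of $dV$ does, so $\alpha$ is a contact form there. Since $\omega_1\wedge dw\wedge dz=0$ its kernel is the complex tangent space. Positivity of $\omega_1$ on the fibres makes $\alpha|_N$ a positive multiple of $d^cr$, and positivity on the complex tangents to the level sets of $r$ gives $d\alpha\ge0$ on $\ker\alpha$. Hence $dd^cr>0$ on $\ker\alpha$.
\end{prf}

\section{Higgs bundles}
\subsection{The equations}

Take $P=w^n+a_2w^{n-2}+\dots+a_n$ with $a_j\in H^0(\Sigma,K^j)$. The Higgs bundles of \cite{Hit1} have
$$E=K^{(n-1)/2}\oplus K^{(n-3)/2}\oplus\dots\oplus K^{-(n-1)/2}$$
and the first summand generates $E$ under the Higgs field. We may therefore regard a fibre of $E$ as the polynomials in $w$ modulo $P$, and write $\Phi=nA\,dz$ where $A$ is multiplication by $w$. We refer to $P=0$ as the spectral curve, although it is that of $\Phi/n$. The orthogonal structure $Q(f,f')$ is the coefficient of $w^{n-1}$ in $ff'$ modulo $P$.

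By \cite{Hit0},\cite{Sim1},\cite{Hit1} there is a unique Hermitian metric $H$, the harmonic metric, for which $Q:E\to E^*$ is an isometry and the curvature $F=[\nabla_z,\nabla_{\bar z}]$ of the Chern connection satisfies
\begin{equation}\label{higgs}
F=n^2[A^*,A].
\end{equation}
The connection $\nabla+\Phi+\Phi^*$ is then flat. Writing $Q(f,f')=\langle f,\jmath f'\rangle$ defines an antiunitary involution $\jmath$ with $\jmath A\jmath=A^*$.

For an endomorphism $Y$ we write $\|Y\|$ for the operator norm, $|Y|$ for the Hilbert--Schmidt norm and $\re Y=(Y+Y^*)/2$, and we put $\tr_n=n^{-1}\tr$ and $|Y|_n^2=\tr_nYY^*$. If $Y$ commutes with $A$ then (\ref{higgs}) gives Simpson's identity
\begin{equation}\label{simpson}
-\langle[F,Y],Y\rangle=n^2|[A^*,Y]|^2,
\end{equation}
and in particular
\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}|A|_n^2=|\nabla_zA|_n^2+n^2|[A^*,A]|_n^2.
\end{equation}

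\subsection{A bound for the Higgs field}

The usual estimate for $\Phi$ in terms of its eigenvalues \cite{Sim2} has constants which depend on the rank. We need the correct dependence, and obtain it from the exponential of $\Phi$.

\begin{prp}\label{exp}
Let $|\xi|=1$, $b>0$, and suppose that in some coordinate $\|\exp(tn\xi A(z))\|\le e^{n(\kappa t+b)}$ for $|z-z_0|\le\delta$ and $0\le t\le\delta$. Then $\re(\xi A(z_0))\le\kappa+2b/\delta$.
\end{prp}
\begin{prf}
Put $\Theta=n\xi A$, $Y=e^{t\Theta}$ and $\psi(z,t)=\log\|Y\|^2$, so that $F=[\Theta^*,\Theta]$. Suppose a smooth function $\tilde\psi$ touches $\psi$ from above at a point. Choose unit vectors there with $Yv=\|Y\|v'$ and $Y^*v'=\|Y\|v$, and let $d=\langle Fv,v\rangle-\langle Fv',v'\rangle$.

Extend $v$ holomorphically with $\nabla v=0$ at the point. Since $\psi\ge\log|Yv|^2-\log|v|^2$ we get $\tilde\psi_{z\bar z}\ge d$. When $t$ increases by $\sigma$, the increase in $\psi$ is at least $\log|e^{\sigma\Theta}v'|^2$ and also at least $\log|e^{\sigma\Theta^*}v|^2$. The second derivatives of these at $\sigma=0$ are $\langle Fv',v'\rangle$ and $-\langle Fv,v\rangle$, plus in each case the variance of $\Theta+\Theta^*$ in the given vector. So $2\tilde\psi_{tt}\ge-d$, and $2\tilde\psi_{tt}+\tilde\psi_{z\bar z}\ge0$.

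The function $2n\kappa t+2nb\delta^{-2}(|z-z_0|^2+t(2\delta-t))$ satisfies the opposite strict inequality and dominates $\psi$ on the boundary of the cylinder. It therefore dominates $\psi$ inside. Both vanish at $(z_0,0)$, and we compare their derivatives in $t$ there.
\end{prf}

\begin{prp}\label{bound}
If the spectral curve lies in $\{|w|\le R_0\}$ then $\|A\|<R=8R_0+45$.
\end{prp}
\begin{prf}
Let $a=\max\|A\|$, which we may assume is at least $R_0$. Lift to the Poincar\'e disc, with the maximum at the centre. On $|z|\le1/2$ the coefficient $A$ has norm at most $2a$ and eigenvalues at most $2R_0$. Newton's interpolation formula at the eigenvalues gives
$$\|e^{tn\xi A}\|\le e^{2nR_0t}\sum_{j<n}\frac{(4nat)^j}{j!}\le16^ne^{n(2R_0+a/4)t}.$$
By Proposition \ref{exp} the numerical radius at the centre is at most $2R_0+a/4+4\log16$. It is also at least $a/2$.
\end{prf}

Together with (\ref{bochner}) this shows that, on compact subsets of a coordinate disc,
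\begin{equation}\label{w12}
\int|\nabla_zA|_n^2+n^2|[A^*,A]|_n^2\le C.
\end{equation}

\subsection{The filtration}

Let $E_j\subset E$ be the holomorphic subbundle of polynomials of degree less than $j$, with orthogonal projection $\pi_j$. Let $p_j$ be the monic polynomial of degree $j$ orthogonal to $E_j$, and $\nu_j=|p_j|_H$. The annihilator of $E_j$ under $Q$ is $E_{n-j}$, so
$$\jmath\pi_j\jmath=1-\pi_{n-j},\qquad\nu_j\nu_{n-1-j}=1.$$
From now on $k=\lfloor n/2\rfloor$, so that $E_k$ is a maximal isotropic subbundle, and $\Psi=\adj(w-A)$. The first part of the next proposition is a weak form of the estimate of Li \cite{Li}, and we give her argument.

\begin{prp}\label{filt}
We have $\log\det H|_{E_j}\le2nj$ in the basis $1,w,\dots,w^{j-1}$, and $\nu_k\le C$. Moreover, for $f\in E_k$,
\begin{equation}\label{eval}
|f(w)|^2\le|\Psi|\,|f|_H^2,\qquad |p_k(w)|^2\le C(1+|w|)\,|\Psi|.
\end{equation}
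\end{prp}
\begin{prf}
The function $L_j=\sum_{i<j}\log\nu_i^2+\frac12j(n-j)\log\lambda$ is globally defined, and $L_0=L_n=0$. The curvature of $E_j$ is at most $\pi_jF\pi_j$, and $\tr\pi_j[A^*,A]\le|(1-\pi_j)A\pi_j|^2=\nu_j^2/\nu_{j-1}^2$. Hence
$$\lambda^{-1}(L_j)_{z\bar z}\ge j(n-j)-n^2e^{L_{j+1}-2L_j+L_{j-1}}.$$
So the second differences of the numbers $\max L_j$ are at least $-\log(n^2/j(n-j))$. These logarithms have sum at most $2n$, which gives $\max L_j\le2nj$.

For odd $n$ we have $\nu_k=1$. For even $n$ we have $\nu_k\nu_{k-1}=1$ and $\nu_k\le R\nu_{k-1}$.

Finally, with $y$ as the variable, $\Psi$ is multiplication by the monic polynomial $(P(w)-P(y))/(w-y)$ of degree $n-1$. Dividing $f^2$ by $y-w$ we find $Q(\Psi f,f)=f(w)^2$ if $\deg f^2<n$, and $Q(\Psi f,f)=f(w)^2-P(w)$ if $f^2$ is monic of degree $n$. Since $|P|\le\|w-A\|\,|\Psi|$, this gives (\ref{eval}).
\end{prf}

\section{The adjugate}\label{adjugate}

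We now fix a sequence of spectral curves, of degrees $n\to\infty$, which lie in one compact set. We assume that $h_n=n^{-1}\log|P|^2$ converges in $L^1_{\rm loc}$ to $h\in\cP$, as it always does along a subsequence. Until the end of Section \ref{classical} we pass to further subsequences freely.

By (\ref{w12}), for each polynomial $q$ in two noncommuting variables the functions $\tr_nq(A,A^*)$ are bounded in $W^{1,2}_{\rm loc}$, and $|[A^*,A]|_n\to0$ in $L^2$. So we may suppose that they all converge almost everywhere. For almost every $z$ the limit is a positive functional which ignores the order of the variables, and hence
\begin{equation}\label{traces}
\tr_nq(A,A^*)\to\int q(w,\bar w)\,d\mu_z
\end{equation}
for a probability measure $\mu_z$ on $\{|w|\le R\}$. By polynomial approximation, if $q(A,A^*)$ is Hermitian its eigenvalue distribution converges to the image of $\mu_z$ under $q$. Let $\mu$ be the resulting measure on $X$ and
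$$U(z,w)=\int\log|w-w'|^2\,d\mu_z(w').$$
Comparing expansions at infinity, $U=h$ for $|w|>R$. In view of (\ref{w12}) we may also suppose that
$$\Gamma^2=4\lim\int_\Sigma n^2|[A^*,A]|_n^2$$
exists.

\begin{prp}\label{sub}
The weights $u_n=(n-1)^{-1}\log|\Psi|^2$ are plurisubharmonic, and a subsequence converges in $L^1_{\rm loc}$ to some $u\in\cP_b$. This limit satisfies $u\ge-4$, $h\le u\le U$ almost everywhere, and $\MA(u)\ge4\,dV$ on $\{u>h\}$.
\end{prp}
\begin{prf}
\noindent1. Put $B=w-A$ and $\psi=\log|\Psi|^2$. The section $\Psi$ is holomorphic on $X$, commutes with $A$, and vanishes nowhere by (\ref{eval}). Let $\perp$ denote the component orthogonal to $\Psi$. By (\ref{simpson}) the complex Hessian of $\psi$ is $|\Psi|^{-2}$ times the Gram matrix of $(\nabla_z\Psi)^\perp,\Psi_w^\perp$, with $n^2|[B^*,\Psi]|^2/|\Psi|^2$ added to the $z\bar z$ entry. So $\psi$ is plurisubharmonic and
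\begin{equation}\label{hess}
\det(\psi_{j\bar k})\ge n^2\,|\Psi_w^\perp|^2\,|[B^*,\Psi]|^2/|\Psi|^4.
\end{equation}

\noindent2. We have $|\Psi|\le\sqrt n\|B\|^{n-1}$, and taking $f=1$ in Proposition \ref{filt} gives $|\Psi|\ge e^{-2n}$. So a subsequence of the $u_n$ converges to a plurisubharmonic $u\ge-4$. From $B\Psi=P$ we get $u\ge h$. There is equality for $|w|>R$, where $B^{-1}$ is bounded, and so $u\in\cP_b$. In terms of the singular values of $B$ it is clear that $\epsilon|\Psi|^2\le\det(B^*B+\epsilon)$. Hence $u\le\int\log(|w-w'|^2+\epsilon)\,d\mu_z(w')$, and letting $\epsilon\to0$ gives $u\le U$.

\noindent3. Differentiating $B\Psi=\Psi B=P$ in $w$ gives $B\Psi_w=\Psi_wB=P'-\Psi$, and we know that $\tr\Psi=P'$ and $\Psi_w^\perp=\Psi_w-\psi_w\Psi$. It follows that
\begin{align*}
\langle\Psi_w^\perp,B^*\Psi+\Psi B^*\rangle&=-2|\Psi|^2+2|P'|^2-2\psi_wP\bar P',\\
|B^*\Psi+\Psi B^*|^2&=|[B^*,\Psi]|^2+4n|P|^2.
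\end{align*}
On a compact set the functions $\psi_{w\bar w}=|\Psi_w^\perp|^2/|\Psi|^2$, $\psi_w$ and $P'/P$ have $L^1$ norm $O(n)$, so outside a set of measure $O(1/n)$ they are bounded by $n^2$. If in addition $|P|\le e^{-\eta n}|\Psi|$ for a fixed $\eta>0$, the terms containing $P$ or $P'$ are exponentially small. The Cauchy--Schwarz inequality and (\ref{hess}) then give $\det((u_n)_{j\bar k})\ge4-o(1)$.

\noindent4. Let $\Delta$ be a constant coefficient operator $\sum g^{j\bar k}\partial_j\partial_{\bar k}$ with $(g^{j\bar k})$ positive of determinant one. At the points just considered $\Delta u_n\ge4-o(1)$, and everywhere $\Delta u_n\ge0$. Since $u_n\to u$ and $h_n\to h$ in measure, we obtain $\Delta u\ge4\cdot1_{\{u>h\}}$ as distributions. This holds for all such $\Delta$, so the convolutions with a smoothing kernel $\rho_\delta$ satisfy $\det((u*\rho_\delta)_{j\bar k})\ge4(1_{\{u>h\}}*\rho_\delta)^2$. Now let $\delta\to0$.
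\end{prf}

\section{Bergman metrics}

For the opposite inequality we compare $H$ on $E_k$ with an $L^2$ metric. Let $u$ be the limit in Proposition \ref{sub}. Call a smooth weight $\varphi$ {\it $\epsilon$-admissible} if $\varphi>u$ on all of $\bar X$ and $\hat\varphi=\varphi+\epsilon\log\lambda$ has K\"ahler curvature form on $\bar X$. We write $c=c(\hat\varphi)>0$, and $e$ for the maximum of $\varphi-u$ on $\Sigma_\infty$. The following measure records the relative eigenvalues $s$ of the two metrics, together with the places where the eigenvectors are concentrated.

\begin{prp}\label{berg}
For $\epsilon$-admissible $\varphi$ there is a measure $\Lambda$ on $[0,\infty]\times\bar X$ which projects to $\mu_\varphi$ and has these properties, where $s$ is the first coordinate:
\begin{enumerate}
\item[(i)] $s\ge\varphi-u$ almost everywhere;
\item[(ii)] for every $\kappa>0$,
$$\int sc\,d\Lambda\le4(\kappa+R^2)\int\log\Big(1+\frac{|w|^2}{\kappa}\Big)d\mu_\varphi-4\int|w|^2d\mu+C(\epsilon+e);$$
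\item[(iii)] for every smooth bounded nondecreasing $\vartheta$ with $0\le\vartheta(s)\le s$,
$$\int\vartheta(s)\,c\,d\Lambda\le\Gamma\Big(\int\vartheta(s)^2d\Lambda\Big)^{1/2}+C\epsilon.$$
\end{enumerate}
The constant $C$ depends only on $\Sigma$, $R$ and an upper bound for $\varphi-\varphi_0$.
\end{prp}

\begin{prf}
\noindent1. Put $\psi=(k+1)\varphi+(\frac{n-1}2-k)\log\lambda$ and define a metric $H_\varphi$ on $E_k$ by $\|f\|_\varphi^2=\int_\C|f(w)|^2e^{-\psi}d^2w$. This is the natural metric on the direct image of $K_{\bar X/\Sigma}\otimes L$, for a line bundle $L$ of fibre degree $k+1$ with a smooth, fibrewise positive metric $\psi$. We use two facts about it. The first is Berndtsson's inequality for the curvature \cite[Theorem 1.2]{Ber}:
$$\langle F_\varphi f,f\rangle_\varphi\ge\int c(\psi)|f|^2e^{-\psi}d^2w.$$
Here $c(\psi)\ge(k+1)c-2\epsilon(k+1)-1$. The second is that for an orthonormal basis $f_a$ the measures $m_a=|f_a|^2e^{-\psi}d^2w$ satisfy
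\begin{equation}\label{tian}
\sum_am_a=(k+O(1))\,\mu_{\varphi,z}
\end{equation}
uniformly on $\bar X$, and that this remains true after twisting by a fixed Hermitian line bundle \cite[Theorem 4.1.1]{MM}. In particular $|f(w)|^2\le Ck\,e^{(k-1)\varphi}\|f\|_\varphi^2$. In this and the other pointwise estimates $C$ may depend on $\varphi$, but such constants disappear in the limit.

\noindent2. Let $\chi$ be a continuous weight and $\eta>0$. If $\ell$ is large, the maximum principle for $f/w^{k-1}$ on $|w|\ge\ell$ shows that for $f\in E_k$
\begin{equation}\label{extend}
|f|^2\le e^{(k-1)\chi}\text{ on }|w|\le\ell\quad\Longrightarrow\quad|f|^2\le e^{(k-1)(\chi+\eta)}\text{ everywhere.}
\end{equation}
If $\chi\ge u$, then Hartogs's lemma, (\ref{eval}) and (\ref{extend}) give, for any $\eta>0$ and large $n$,
\begin{equation}\label{point}
|f(w)|^2\le e^{(k-1)(\chi+\eta)}|f|_H^2.
\end{equation}
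Write $H=H_\varphi(e^S\cdot,\cdot)$ on $E_k$. Choosing $\chi\le\varphi-2\eta$ in (\ref{point}) shows that $S\ge0$. A monomial of degree less than $k$ has $\|w^j\|_{\varphi_0}^2\ge e^{-Ck}$, so with Proposition \ref{filt} we have
\begin{equation}\label{trS}
\tr S=\log\det H|_{E_k}-\log\det H_\varphi\le Ck^2.
\end{equation}

Take the $f_a$ to be eigenvectors of $S$, with eigenvalues $s_a$. Let $\Lambda_n$ be the integral over $\Sigma$ of $k^{-1}\sum_a\delta_{s_a/k}\otimes m_a$, and $\Lambda$ a weak limit. By (\ref{tian}) it projects to $\mu_\varphi$. Since $|f_a|_H^2=e^{s_a}$, (\ref{point}) shows that the set where $\varphi-\chi>s_a/k+2\eta$ has $m_a$-measure at most $Ce^{-k\eta}$. Letting $\eta\to0$ and $\chi$ decrease to $u$, we obtain (i).

\noindent3. Let $\vartheta$ be as in (iii), or else $\vartheta(s)=s$, and put $S'=k\vartheta(S/k)$, with eigenvalues $s_a'$. The curvature of $(E_k,H)$ is $F_\varphi-\partial_{\bar z}(e^{-S}\nabla_z^\varphi e^S)$. Integration by parts, as in \cite{Sim1}, gives
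$$-\int_\Sigma\tr\big(S'\,\partial_{\bar z}(e^{-S}\nabla_z^\varphi e^S)\big)=\int_\Sigma\sum_{a,b}\frac{1-e^{s_b-s_a}}{s_a-s_b}\,\frac{s_a'-s_b'}{s_a-s_b}\,|(\nabla_z^\varphi S)_{ab}|^2\ge0.$$
This curvature is also at most $\pi_kF\pi_k$. Extend $S$ and $S'$ by zero on $E_k^\perp$. Then Berndtsson's inequality and (\ref{trS}) give
\begin{equation}\label{curv}
\int\vartheta(s)\,c\,d\Lambda_n\le k^{-3}\int_\Sigma\tr(FS')+C\epsilon+o(1).
\end{equation}
Since $\jmath F\jmath=-F$ and $\jmath E_k\perp E_k$ we have $|\pi_kF\pi_k|^2\le|F|^2/2$. So $\limsup k^{-3}\int_\Sigma|\pi_kF\pi_k|^2\le\Gamma^2$, and (iii) follows by the Cauchy--Schwarz inequality.

\noindent4. For (ii) we must bound $\tr(S[A^*,A])$. Consider multiplication by $w$ as a map $\cA:E_k\to E_{k+1}=E_k\oplus\C p_k$, and put $\cA_t=e^{-tS/2}\cA e^{tS/2}$. This is the matrix of $\cA$ when the metric on $E_k$ is changed to $H(e^{-tS}\cdot,\cdot)$, and $p_k$ stays orthogonal to $E_k$ with the same length. At $t=1$ one singular value may be exponentially large, so we use an energy which grows only logarithmically. Let
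$$g(x)=\int_0^{R^2}\log^+\frac xy\,dy,$$
which equals $x$ for $x\le R^2$ and $R^2(1+\log(x/R^2))$ for $x\ge R^2$. Define
$$\cE(t)=\tr g(\cA_t^*\cA_t)=\int_0^{R^2}\max_{j\ge0}\,\log\big(y^{-j}\|{\wedge^j}\cA_t\|^2\big)\,dy.$$
By the three lines theorem $\log\|{\wedge^j}\cA_t\|$ is convex in $t$, and so $\cE$ is convex. As $\|A\|<R$, near $t=0$ we have $\cE(t)=|\cA_t|^2$. Using $S\ge0$,
\begin{equation}\label{convex}
\tr(S[A^*,A])\le\tr S(A^*A-A\pi_kA^*)=\cE'(0)\le\cE(1)-\cE(0).
\end{equation}

Now $\cE(0)=\tr\pi_kA^*A$, and applying $\jmath$ this is also $\tr(1-\pi_{n-k})AA^*$. The sum of the two expressions differs from $\tr A^*A$ by at most $R^2+n|[A^*,A]|_n$. So by (\ref{w12}) and (\ref{traces}),
\begin{equation}\label{E0}
k^{-1}\int_\Sigma\cE(0)\to\int|w|^2d\mu.
\end{equation}

\noindent5. It remains to estimate $\cE(1)$. Let $\|f\|_\varphi=1$ and let $f_0$ be the coefficient of $w^{k-1}$ in $f$. Then
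$$\cA f=(wf-f_0p_k)+f_0p_k,\qquad wf-f_0p_k\in E_k.$$
By step 1, $|f_0|^2\le Ck\,e^{ke}$. By (\ref{eval}) and Hartogs's lemma, $|p_k(w)|^2\le Ce^{(k-1)\varphi}$ on any given disc $|w|\le\ell$. Applying (\ref{extend}) to $wf-f_0p_k$ and using $\nu_k\le C$, we get $\log\|\cA_1\|^2\le k(e+o(1))$.

On the hyperplane $E_{k-1}$ the form $\cA_1^*\cA_1$ is just $W(f)=\|wf\|_\varphi^2$. The eigenvalues of the two forms interlace, and $g(x)\le(\kappa+R^2)\log(1+x/\kappa)$, as one sees by differentiating. Hence
$$\cE(1)\le kR^2(e+o(1))+(\kappa+R^2)\log\det(1+W/\kappa).$$
Put $l=\log(1+|w|^2/\kappa)$. The last determinant is the ratio of the Gram determinants of $E_{k-1}$ for the weights $\psi-l$ and $\psi$. The Gram determinant for $\psi-tl$ is an integral of the squared Vandermonde determinant against a product measure, so by H\"older's inequality its logarithm is convex in $t$. Thus $\log\det(1+W/\kappa)$ is at most the derivative at $t=1$, which is the integral of $l$ against the measure $\sum m_a$ for $E_{k-1}$ and $\psi-l$. But $\psi-l$ is a smooth metric on a line bundle of fibre degree $k$, and $E_{k-1}$ is the corresponding direct image. So (\ref{tian}) applies, and
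\begin{equation}\label{E1}
\limsup k^{-1}\int_\Sigma\cE(1)\le Ce+(\kappa+R^2)\int l\,d\mu_\varphi.
\end{equation}
Since $n^2/k^2\to4$, (ii) follows from (\ref{higgs}), (\ref{curv}), (\ref{convex}), (\ref{E0}) and (\ref{E1}).
\end{prf}

\section{The classical limit}\label{classical}

\begin{thm}\label{limit}
Take a sequence of points in the higher Teichm\"uller spaces for $SL(n,\R)$, $n\to\infty$, with Higgs fields $nA\,dz$. Suppose that the spectral curves of $A$ lie in a fixed compact subset of $T^*\Sigma$ and that $n^{-1}\log|\det(w-A)|^2\to h$ in $L^1_{\rm loc}$. Then
$$\frac1{n-1}\log|\adj(w-A)|^2\to u\quad\text{in }L^1_{\rm loc},$$
where $u$ is the unique solution of the obstacle problem (\ref{obst}). For every polynomial $q$ in two noncommuting variables and every $p<\infty$,
$$\frac1n\tr q(A,A^*)\to\int q(w,\bar w)\,d\mu_{u,z}\quad\text{in }L^p_{\rm loc}\text{ on each coordinate disc.}$$
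\end{thm}

\begin{prf}
By Proposition \ref{unique} it is enough to show that any subsequential limit $u$, as in Section \ref{adjugate}, solves (\ref{obst}) and has $\mu=\mu_u$.

\noindent1. Let $v\in\cP_b$ satisfy $v\ge u$, with equality outside a compact set. We claim that
\begin{equation}\label{key}
\int(v-u)\MA(v)\le4\int(v-U)\,dV.
\end{equation}
On a compact K\"ahler manifold every potential is a decreasing limit of smooth K\"ahler potentials in the same class \cite{BK}. So for each $\epsilon>0$ there are $\epsilon$-admissible weights $\varphi_j$ decreasing to $v$. By (i) of Proposition \ref{berg}, the left hand side of (ii) is at least $\pi^{-1}\int(\varphi_j-u)\MA(\hat\varphi_j)$. By the Bedford--Taylor convergence theorem the lower limit of this is at least
$$\frac1\pi\int(v-u)\MA(v+\epsilon\log\lambda)\ge\frac1\pi\int(v-u)\MA(v).$$
On the right hand side $e\to0$ by Dini's theorem. Moreover, if $\varphi_\infty(z)$ is the value of $\varphi-\log|w|^2$ at infinity, then
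$$\int\log\Big(1+\frac{|w|^2}\kappa\Big)d\mu_{\varphi,z}=\frac1\pi\int\frac{\kappa\,\varphi\,d^2w}{(\kappa+|w|^2)^2}-\varphi_\infty(z)-\log\kappa,$$
so these integrals converge to the ones for $v$. Now let $\epsilon\to0$ and $\kappa\to\infty$. The right hand side becomes $4\int|w|^2(d\mu_v-d\mu)$, and the integration by parts which gave (\ref{moment}) yields (\ref{key}).

\noindent2. Take $v=u$. Since $u\le U$, it follows that $u=U$ almost everywhere, and so $\mu=\mu_u$.

\noindent3. Let $\chi\ge0$ be a continuous function of compact support and $t>0$. Choose continuous weights $f_j$ decreasing to $u$ and equal to $u$ outside a fixed compact set, and let $v_j$ be the largest plurisubharmonic weight below $f_j+t\chi$. Then $v_j\ge u$, with equality outside a compact set, and $\MA(v_j)$ is carried by $\{v_j=f_j+t\chi\}$. So (\ref{key}) gives
$$t\int\chi\MA(v_j)\le4\int(f_j-u+t\chi)\,dV.$$
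The $v_j$ decrease to a weight $v^t$ with $u\le v^t\le u+t\chi$, and in the limit $\int\chi\MA(v^t)\le4\int\chi\,dV$. Letting $t\to0$ shows that $\MA(u)\le4\,dV$. The rest of (\ref{obst}) is Proposition \ref{sub}.
\end{prf}

The case $q=AA^*$ gives the asymptotics of the energy density of the harmonic maps. The case $q=A^m$ shows that the normalized invariant polynomials converge to $\int w^m\,d\mu_{u,z}$, and up to a constant these are the differentials $\alpha_m$ of \cite{Hit2}.

\begin{ex}
One can start from the differentials themselves. Let $\alpha_m\in H^0(\Sigma,K^m)$, $m\ge2$, satisfy $|\alpha_m|\le\delta^m$ with $\delta=1/40$, and take the point of rank $n$ with $\tr_nA^m=\alpha_m$ for $2\le m\le n$. Then $P$ is the polynomial part of $\Xi^n$, where $\Xi=w\exp(-\sum\alpha_m/mw^m)$. Cauchy's formula on $|w|=2\delta$ shows that $P/\Xi^n\to1$ on $|w|\ge4\delta$, and that $|P|\le(5\delta)^n$ on $|w|\le4\delta$ for large $n$. So any two subsequential limits $h$ agree outside the latter set, and on it they are less than $-4$ and hence less than $u$. They therefore have the same solution of (\ref{obst}). The whole sequence $u_n$ converges, and its limit has moments $\alpha_m$ for every $m$.
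\end{ex}

\section{Quantization}

We now ask which $u$ occur. Let us say that a sequence of spectral curves {\it quantizes} a folded hyperk\"ahler metric on $D$, with potential $u$, if the curves eventually lie in any neighbourhood of $D$, and $h_n\to h$ where $h\le u$ with equality outside $D$. By Proposition \ref{fold} and Theorem \ref{limit}, the forms $\frac i4\partial\bar\partial u_n$ then converge as currents to $\omega_1$ on $D$ and to zero outside.

\begin{thm}\label{all}
The limits in Theorem \ref{limit} are exactly the $u\in\cP_b$ with $\MA(u)\le4\,dV$. Every folded hyperk\"ahler metric on a disc bundle in $T^*\Sigma$ is quantized by a sequence of spectral curves, one of each degree.
\end{thm}

\begin{prf}
Suppose first that $D$ is a smooth disc bundle with strictly pseudoconcave boundary, and that $u\in\cP_b$ is pluriharmonic outside $D$ and strictly plurisubharmonic in its interior. We shall construct curves which eventually lie in any neighbourhood of $D$ and have $h_n\to u$. By Proposition \ref{fold} this proves the second statement.

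\noindent1. Choose the defining function $r$ to be constant outside a compact set, plurisubharmonic where $r\le\eta$ and strictly so where $|r|\le\eta$, for some $\eta>0$. For small $\delta$ the weight $\varphi=u+\delta(r+\delta)$ is plurisubharmonic, and strictly so on $\{r>-\eta\}$. Outside $D$ we have $e^u=|\Xi|^2$, where $\Xi=w+O(1/w)$ is a holomorphic section of the pull-back of $K$. Let $\chi$ be a cut-off function equal to $1$ on $\{r\le-\delta/2\}$ and $0$ on $\{r\ge-\delta/4\}$.

On the support of $d\chi$ we have $\varphi\ge u+\delta^2/2$, so $\bar\partial(\chi\Xi^n)$ is exponentially small for the weight $n\varphi$. The canonical bundle of $X$ is trivial and the complement of a fibre is Stein. So for large $n$ H\"ormander's theorem \cite{Dem} gives a solution of $\bar\partial v=\bar\partial(\chi\Xi^n)$ with $\int|v|^2e^{-n\varphi}dV\le1$. This bound forces $v=O(|w|^{n-2})$ at infinity, and so $P^0=\chi\Xi^n-v$ is a polynomial $w^n+a_2w^{n-2}+\dots+a_n$.

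\noindent2. Let $\mathcal S$ be the Hilbert space of holomorphic sections $f$ of the pull-back of $K^n$ with $\int|f|^2e^{-n\varphi}dV<\infty$. They are polynomials of degree at most $n-2$, so $\dim\mathcal S=O(n^2)$. At each point $y\in D$ there is a unit vector with $|f(y)|^2\ge C^{-1}e^{n\varphi(y)}$. To see this, apply the Ohsawa--Takegoshi theorem on a small ball, cut off, and correct using the weight $n\varphi$ with a logarithmic pole added at $y$ \cite{Dem}. Averaging over the unit sphere of $\mathcal S$, the mean of $\log|P^0(y)+f(y)|^2$ is at least that of $\log|f(y)|^2$, which is at least $n\varphi(y)-O(\log n)$. So for some unit vector $f$ the polynomial $P=P^0+f$ has
$$\int_D(h_n-u)\,dV\ge-o(1).$$

\noindent3. On $\{r\le-2\delta\}$ we have $\varphi\le u-\delta^2$. There the mean value inequality, together with the maximum principle at infinity, shows that $P/\Xi^n\to1$ uniformly. The $L^2$ bounds also show that any limit of the $h_n$ is at most $\max(u,\varphi)\le u+C\delta$. Now let $\delta\to0$ slowly as $n\to\infty$. The curves eventually lie in any neighbourhood of $D$, and any limit $h$ satisfies $h\le u$, $h=u$ outside $D$, and $\int_D(h-u)\,dV\ge0$. So $h_n\to u$.

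\noindent4. For arbitrary $u\in\cP_b$ take $D=\{|w|^2\le L\lambda\}$ with $L$ large. Define $u_L\in\cP_b$ to be $\log|w|^2$ outside $D$ and $\log(L\lambda)+|w|^2/(L\lambda)-1$ on $D$. It is strictly plurisubharmonic in the interior, so the construction applies to $(1-\epsilon)u+\epsilon u_L$. A diagonal sequence has $h_n\to u$. If $\MA(u)\le4\,dV$ then $u$ solves (\ref{obst}) with $h=u$, and so it is the limit in Theorem \ref{limit}.
\end{prf}

\section{Holonomy}

Throughout this section we fix a folded hyperk\"ahler metric on $D$, with potential $u$, and a sequence of spectral curves which quantizes it.

\subsection{The connection}

The $SU(\infty)$-connection on $M$ is the $\omega_1$-orthogonal to the fibres. The horizontal lift of $\partial_z$ is $\partial_z+\beta\partial_w$, where $\beta=-u_{z\bar w}/u_{w\bar w}$. As the horizontal derivative of $w$, the function $\beta$ is smooth and even on $M$, and so continuous on $D$. Put $J=c(u)/2=2/u_{w\bar w}$, which is bounded on $D$. Then $u_{z\bar z}=(|\beta|^2+J^2)u_{w\bar w}$. Since the current $\partial\bar\partial u$ has integrable coefficients and compact support, integration by parts in $w$ gives, for a polynomial $q(w,\bar w)$,
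\begin{equation}\label{class}
\begin{aligned}
\partial_z\int q\,d\mu_{u,z}&=\int\beta q_w\,d\mu_{u,z},\\
\partial_z\partial_{\bar z}\int|w|^2d\mu_{u,z}&=\int(|\beta|^2+J^2)\,d\mu_{u,z}.
\end{aligned}
\end{equation}
The next result says that $\nabla_zA$ converges strongly to $\beta$. If $b$ is a polynomial in $w,\bar w$ with coefficients smooth in $z$, we define $b(A)$ by substituting $A,A^*$ in any fixed order.

\begin{prp}\label{strong}
On a coordinate disc $|\nabla_zA-b(A)|_n^2\to\int|\beta-b|^2d\mu_{u,z}$, weakly as measures.
\end{prp}

\begin{prf}
\noindent1. By (\ref{w12}) and $\nabla_zA^*=0$, the function $\partial_z\tr_n(A^iA^{*j})$ differs from $i\tr_n(\nabla_zA\,A^{i-1}A^{*j})$ by a term which tends to zero in $L^1_{\rm loc}$. So Theorem \ref{limit} and (\ref{class}) give $\tr_n(\nabla_zA\;b(A)^*)\to\int\beta\bar b\,d\mu_{u,z}$ weakly. Expanding the square and using (\ref{bochner}) and (\ref{class}),
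$$|\nabla_zA-b(A)|_n^2+n^2|[A^*,A]|_n^2\to\int(|\beta-b|^2+J^2)\,d\mu_{u,z}.$$
Since $\beta$ is a uniform limit of such polynomials, any weak limit of $n^2|[A^*,A]|_n^2$ is at most $\int J^2d\mu_{u,z}$. It is therefore enough to show that no mass is lost, which means that along any subsequence
\begin{equation}\label{gamma}
\Gamma^2\ge\int c(u)^2\,d\mu_u.
\end{equation}

\noindent2. Let $\chi\ge0$ be smooth with compact support in the interior of $D$. For small $t>0$ the weight $v=u+t\chi$ is plurisubharmonic, continuous, and smooth away from $N$. Apply Richberg's smoothing \cite{GZ} to $(1-\epsilon)v+\epsilon\varphi_0+\epsilon\log\lambda$ in a small neighbourhood of $N$, and add a small constant. This gives $\epsilon$-admissible weights which, as $\epsilon\to0$, converge to $v$ uniformly, and smoothly on compact subsets of the interior of $D$.

Let $\Lambda^t$ be a weak limit of the corresponding measures of Proposition \ref{berg}. It projects to $\mu_v$, which is carried by the interior of $D$. By (i) we have $s\ge t\chi$. By (ii) with $\kappa\to\infty$, and (\ref{moment}),
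$$\int s\,c(v)\,d\Lambda^t\le\frac{4t}\pi\int\chi\,dV=t\int\chi\,c(u)\,d\mu_u.$$
Also (iii) holds for $\Lambda^t$ with $c=c(v)$ and no error term.

\noindent3. Replace $s$ by $s/t$ and let $\Lambda^0$ be a weak limit as $t\to0$. It projects to $\mu_u$, and satisfies $s\ge\chi$ and $\int s\,c(u)\,d\Lambda^0\le\int\chi\,c(u)\,d\mu_u$. Since $c(u)>0$ in the interior of $D$, it follows that $s=\chi$ almost everywhere. Now use (iii) for the functions $t\vartheta(s/t)$, where $\vartheta(s)=s$ on $[0,\max\chi]$. In the limit
$$\int\chi\,c(u)\,d\mu_u\le\Gamma\Big(\int\chi^2d\mu_u\Big)^{1/2},$$
and letting $\chi$ approach $c(u)$ gives (\ref{gamma}).
\end{prf}

\subsection{The Finsler metric}

Suppose now that the curves $\partial D_z$ have positive curvature, as they do for the smooth members of Biquard's family close to the canonical model. Then
$$\|\xi\|_D=\max_{w\in D_z}2\re(w\xi)$$
is a Finsler metric, not necessarily reversible. Let $d_D(z,z')$ be the distance from $z$ to $z'$ on the universal covering $\tilde\Sigma$, which we take to be the unit disc. Let $T_n(z,z'):E_{z'}\to E_z$ be parallel transport for $\nabla+\Phi+\Phi^*$. Then $\log\|T_n(z,z')\|$ is the distance between the images of $z$ and $z'$ under the harmonic map to $SL(n,\R)/SO(n)$, for the invariant Finsler metric given by the largest singular value.

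\begin{thm}\label{holonomy}
For any quantization of a folded hyperk\"ahler metric with strictly convex fibres,
$$\frac1n\log\|T_n(z,z')\|\to d_D(z,z')$$
locally uniformly on $\tilde\Sigma\times\tilde\Sigma$. In particular the representations satisfy $n^{-1}\log\|\rho_n(\gamma)\|\to d_D(z,\gamma z)$ for all $\gamma\in\pi_1(\Sigma)$, where the norm is that of the harmonic metric at $z$. Moreover every geodesic of the Finsler metric on $\tilde\Sigma$ is minimizing.
\end{thm}

\begin{prf}
The adjoint of $T_n(z,z')$ is obtained by solving
\begin{equation}\label{ode}
\nabla_tf=2n\re(\dot\gamma A)f
\end{equation}
along any path $\gamma$ from $z$ to $z'$. By Proposition \ref{bound} the functions $n^{-1}\log\|T_n\|$ are uniformly Lipschitz.

\noindent1. On a compact set disjoint from $D$ the $h_n$ are eventually pluriharmonic, so they converge uniformly to $u$. By Hartogs's lemma $u_n\le u+o(1)$, and hence $\|(w-A)^{-1}\|\le|\Psi|/|P|\le e^{o(n)}$ there. Take a contour closely surrounding $D_{z_0}$. It surrounds $D_z$ for $z$ near $z_0$, and Cauchy's formula gives $\|e^{tn\xi A}\|\le e^{n(\kappa t+o(1))}$, where $\kappa$ is the maximum of $\re(w\xi)$ on the contour. By Proposition \ref{exp}, $2\re(\xi A)\le\|\xi\|_D+o(1)$ uniformly for unit vectors $\xi$. So (\ref{ode}) gives
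$$\limsup n^{-1}\log\|T_n(z,z')\|\le d_D(z,z').$$
The theorem will follow if we prove that, for each geodesic $\gamma:[0,\ell]\to\tilde\Sigma$ of unit speed,
\begin{equation}\label{lower}
\liminf n^{-1}\log\|T_n(\gamma(0),\gamma(\ell))\|\ge\ell.
\end{equation}

\noindent2. Consider on the sphere $M_{\gamma(t)}$ the function $g=1-2\re(w\dot\gamma)\ge0$. It vanishes at a single point $m(t)$, which lies on the fold. This zero is a nondegenerate minimum, by strict convexity in the direction of the fold and because $r=x^2$ in the transverse direction.

We claim that the curve $m(t)$ is horizontal. The horizontal distribution is invariant under the involution, so it is tangent to $N$. At a point of $N$ which maximizes $\re(w\xi)$, the contraction of $dw\wedge dz$ with the horizontal lift of $\xi$ is $-\xi(dw-\beta\,dz)$. The real part of this vanishes on horizontal vectors and on the tangent to $\partial D_z$. So these lifts span the kernel of $\omega_2|_N$, which is the direction of the geodesic flow, and the claim follows.

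The horizontal derivative of $g$ along $\gamma$ is $\dot g=-2\re(\ddot\gamma w+\dot\gamma^2\beta)$. Since the minimum is horizontal, $\dot g$ vanishes to second order at $m(t)$. Hence
\begin{equation}\label{gronclass}
\dot g\le C_0\,g,
\end{equation}
with one constant $C_0$ for all $\gamma$ in a compact neighbourhood $\mathcal U$ in the 3-manifold of initial conditions.

\noindent3. Put $G=1-2\re(\dot\gamma A)$, and let $e_n(\gamma,t)$ be the normalized trace of the positive part of $\nabla_tG-C_0G$. We claim that $e_n\to0$ in $L^1(\mathcal U\times[0,\ell])$. Choose a polynomial $b$ with $|\beta-b|\le\eta$ over a large compact subset of $\tilde\Sigma$, and write
$$\nabla_tG-C_0G=\big[-2\re(\ddot\gamma A+\dot\gamma^2b(A))-C_0G\big]-2\re\big(\dot\gamma^2(\nabla_zA-b(A))\big).$$
The bracket is a polynomial in $A,A^*$, and by (\ref{gronclass}) the corresponding function is at most $C\eta$ on $D$. The last term is controlled by Proposition \ref{strong}. Since $\gamma\mapsto\gamma(t)$ is a submersion, we conclude from Theorem \ref{limit} that $\limsup\iint e_n\le C\eta$. This proves the claim.

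So from any subsequence we can extract another along which, for almost every $\gamma\in\mathcal U$, we have $\int_0^\ell e_n\,dt\to0$ and the eigenvalue distribution of $G(0)$ converges to the image of $\mu_{u,\gamma(0)}$ under $g$. Fix such a $\gamma$.

\noindent4. For $\delta>0$ let $V$ be the sum of the eigenspaces of $G(0)$ with eigenvalue at most $\delta$. The set $\{g<\delta\}$ has positive measure, so $j=\dim V$ is at least a fixed positive multiple of $n$. Transport $V$ by (\ref{ode}), which reads $\nabla_tf=n(1-G)f$, and let $\Pi(t)$ be the orthogonal projection onto its image. Then $\nabla_t\Pi=-2n\re((1-\Pi)G\Pi)$, and so
$$\frac d{dt}\tr\Pi G=\tr(\Pi\nabla_tG)-2n|(1-\Pi)G\Pi|^2\le C_0\tr\Pi G+ne_n.$$
Gronwall's inequality gives $\tr\Pi G\le j\,e^{C_0\ell}(\delta+o(1))$. The logarithm of the volume distortion on $V$ is $n\int_0^\ell(j-\tr\Pi G)\,dt$, and it cannot exceed $j\log\|T_n\|$. Therefore
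$$n^{-1}\log\|T_n(\gamma(0),\gamma(\ell))\|\ge\ell-\ell e^{C_0\ell}(\delta+o(1)).$$
Letting $\delta\to0$ proves (\ref{lower}) along the subsequence for almost every $\gamma$, and then for every $\gamma$ by the Lipschitz bound. The original subsequence was arbitrary, so (\ref{lower}) holds.
\end{prf}

\begin{rmks}
1. The last assertion of Theorem \ref{holonomy} makes no reference to finite rank. With Theorem \ref{all} it shows that a Finsler metric whose unit cotangent bundle is the fold of a hyperk\"ahler metric on the whole disc bundle has no conjugate points.

2. The theorem concerns norms. For the spectral radius of $\rho_n(\gamma)$ it implies that the upper limit of $n^{-1}$ times its logarithm is at most the length of the shortest closed geodesic in the class of $\gamma$. Equality would require an exchange of the limit in $n$ with the limit over powers of $\gamma$, and we have not proved it.

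3. Theorem \ref{limit} produces weak solutions, and we make no claim about the regularity of the free boundary for a general $h$. The limit is determined by $h$, which contains more information than the differentials $\alpha_m$. Whether these alone determine a smoothly folded metric far from the canonical model, as suggested in \cite{Hit2}, is not decided here.
\end{rmks}

\end{document}
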